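\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ff}{\mathsf f}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Mirror symmetry and the conifold gap for the local half K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 2002 Eguchi and Sakai determined the Seiberg--Witten curve of the $E$-string theory with eight arbitrary masses. Its periods are expected to compute the Gromov--Witten invariants of the canonical bundle of a rational elliptic surface. We prove this for all degrees and all values of the masses. In genus zero and one we obtain the predicted closed formulas. In each genus $g\geq 2$ we show that the free energy is a polynomial in one quasi-period over a ring of rational functions, that it satisfies the holomorphic anomaly equation, and that it has the conifold gap at every nodal fibre. Consequently the curve determines the invariants in all genera. The proof combines the modularity theorem of Oberdieck and Pixton, a single flop, and the lower bound for the weights of weak $E_8$ Jacobi forms.
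\end{abstract}

\maketitle

\section{Introduction}
In 1997 Ganor, Morrison and Seiberg \cite{GMS97} described the $E$-string theory on a torus by a pencil of elliptic curves. The pencil depends on the modulus $\tau\in\HH$ of the torus and on a mass vector $\fz\in E_8\otimes\CC$. Eguchi and Sakai \cite{ES02} found its equation for arbitrary $(\tau,\fz)$, and Sakai \cite{Sak17} expressed the coefficients through Jacobi forms. According to mirror symmetry, the periods of this Seiberg--Witten curve count holomorphic curves in a non-compact Calabi--Yau threefold, the local half K3 surface. We first recall the two sides of the prediction.

Let $S\to\PP^1$ be a rational elliptic surface with irreducible fibres, $\sigma$ a section and $\ff$ the fibre class. The orthogonal complement of $\sigma$ and $\ff$ in $H_2(S,\ZZ)$ is $E_8(-1)$. We write $\ell(\beta)\in E_8$ for the component of a class $\beta$ in it. For $\beta\cdot\ff>0$ let $N_{g,\beta}$ be the genus $g$ Gromov--Witten invariant of the total space of $K_S$. With $q=e^{2\pi i\tau}$, the free energies are
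$$
F_g=\sum_{n\geq1}Z_{g,n}Q^n,\qquad Z_{g,n}=\sum_{\beta\cdot\ff=n}N_{g,\beta}\,q^{\beta\cdot\sigma+n/2}\,e^{2\pi i(\ell(\beta),\fz)}.
$$
The curve of Eguchi and Sakai is
\begin{equation}\label{eq:curve}
Y^2=4X^3-\frac{a(u)}{12}X-\frac{b(u)}{216},\qquad a(u)=\sum_{i=0}^4a_iu^{4-i},\quad b(u)=\sum_{j=0}^6b_ju^{6-j},
\end{equation}
where $a_0=E_4(\tau)$ and $b_0=E_6(\tau)$. Let $A_1$ be the Jacobi theta function of $E_8$ and $\Delta=\eta^{24}$. We make an affine change of $u$, and rescale $X$ and $Y$ accordingly, so that
\begin{equation}\label{eq:norm}
a_1=\frac{E_6A_1}{3\Delta},\qquad b_1=\frac{E_4^2A_1}{2\Delta}.
\end{equation}
For large $u$ the periods of $dX/Y$ form a lattice $2\pi\omega(\ZZ+\ZZ\wt\tau)$ with $\omega=u^{-1}+O(u^{-2})$ and $\wt\tau=\tau+O(u^{-1})$. These two series in $u^{-1}$ are uniquely determined by
\begin{equation}\label{eq:periods}
a=E_4(\wt\tau)/\omega^4,\qquad b=E_6(\wt\tau)/\omega^6 .
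\end{equation}
The mirror map $Q=Q(u)$ is defined by
\begin{equation}\label{eq:mirror}
d\log Q=-\omega\,du,\qquad \eta^{12}Q=u^{-1}+O(u^{-2}).
\end{equation}

Minahan, Nemeschansky and Warner \cite{MNW98} derived a modular anomaly equation from the massless curve. It was extended to general masses in \cite{MNVW98} and conjecturally to all genera by Hosono, Saito and Takahashi \cite{HST99}. Oberdieck and Pixton \cite{OP19} proved this equation for the Gromov--Witten invariants. It constrains each $Z_{g,n}$, but it does not involve the curve \eqref{eq:curve} and says nothing directly about the sum over $n$. Using the curve, Sakai \cite{Sak17} proposed expressions for $F_g$ up to genus three, and Huang, Klemm and Poretschkin \cite{HKP13} made extensive computations. Three further properties are expected of such free energies: the holomorphic anomaly equation of \cite{BCOV94}, finite generation as in \cite{YY04}, and the gap at conifold points \cite{HK07,HKR08}. For local $\PP^2$ the first two are theorems of \cite{LP18,CI21} and the third is a theorem of Brini \cite{Bri25}. For toric threefolds, mirror symmetry in all genera is proved in \cite{FLZ20}. The surface $S$ is not toric, and we are not aware of an earlier proof of the following two theorems.

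\begin{theorem}\label{th:low}
Under the mirror map \eqref{eq:mirror} we have
$$
\Big(Q\frac{\partial}{\partial Q}\Big)^2F_0=2\pi i(\tau-\wt\tau),\qquad
F_1=\frac12\log\frac{\omega}{\eta^{12}Q}-\frac1{12}\log\frac{\Delta(\wt\tau)}{\Delta(\tau)}.
$$
\end{theorem}

To state the result in higher genus, let $\cJ$ be the ring of weak $E_8$ Jacobi forms with $\Delta$ inverted. We will see that $a,b\in\cJ[u]$. A prime denotes $d/du$. Put
$$
D=\frac{a^3-b^2}{1728},\qquad U=\frac{3ba'-2ab'}{1728D},\qquad V=\frac{D'}{D}.
$$
Let $e$ be an indeterminate. We extend $d/du$ to a derivation $\delta$ of $\cJ[u,D^{-1},e]$, and define a symbol $\delta P_1$, by
\begin{equation}\label{eq:delta}
\delta e=-\frac{(e^2+a)U}{12}+\frac{eV}{6},\qquad \delta P_1=-\frac{eU+V}{24}.
\end{equation}
Finally, set $\widehat F_2=F_2+E_2(\tau)/96$ and $\widehat F_g=F_g$ for $g\geq3$. We denote the Bernoulli numbers by $B_{2g}$.

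\begin{theorem}\label{th:high}
For each $g\geq2$ there is an element $P_g(u,e)\in D^{2-2g}\cJ[u,e]$, of degree at most $3g-3$ in $e$, with the following properties.
\begin{enumerate}
\item Under the mirror map, $\widehat F_g=P_g\big(u,E_2(\wt\tau)/\omega^2\big)$.
\item The holomorphic anomaly equation holds:
\begin{equation}\label{eq:HAE}
24\frac{\partial P_g}{\partial e}=\delta^2P_{g-1}-\frac{eU-V}{12}\,\delta P_{g-1}+\sum_{h=1}^{g-1}\delta P_h\,\delta P_{g-h}.
\end{equation}
\item Let $u_*$ be a simple zero of $D$. Let $q_*(u)$ and $\omega_*(u)$ be the power series at $u_*$ with $q_*(u_*)=0$, $a=E_4(q_*)/\omega_*^4$ and $b=E_6(q_*)/\omega_*^6$, where the Eisenstein series are regarded as functions of the nome. Put $t_*=\int_{u_*}^u\omega_*\,du$. Then
$$
P_g\big(u,E_2(q_*)/\omega_*^2\big)=\frac{|B_{2g}|}{2g(2g-2)}\,t_*^{2-2g}+O(1).
$$
\end{enumerate}
Properties $(2)$ and $(3)$, together with the condition $F_g=O(u^{-1})$ at infinity, determine all $P_g$ recursively from the curve \eqref{eq:curve}.
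\end{theorem}

In particular every $F_g$ converges for small $Q$. In (3) the series $\omega_*$ is determined up to sign, and the statement does not depend on the sign.

We build the curve from the Gromov--Witten invariants. The free energies $F_0$ and $F_1$ define two Laurent series $a$ and $b$ in a variable $u^{-1}$. The first coefficient that prevents them from being polynomials would be a weak Jacobi form of impossibly small weight, so they are polynomials. The same argument gives the rational functions in higher genus. At one of the twelve zeros of $D$ the gap comes from the multiple covers of $\sigma$, and we transfer it to the others by proving that $D$ is irreducible.

In \S\ref{sec:pre} we collect the results that we quote and prove a vanishing lemma. Theorem \ref{th:low} is proved in \S\ref{sec:low} and Theorem \ref{th:high} in \S\ref{sec:high}. We end in \S\ref{sec:q} with two questions.

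\section{Preliminaries}\label{sec:pre}
A weak Jacobi form of weight $k$ and index $m$ for $E_8$ is a holomorphic function $\varphi$ on $\HH\times(E_8\otimes\CC)$ which satisfies
\begin{align*}
\varphi(\tau,\fz+\lambda\tau+\mu)&=e^{-\pi im((\lambda,\lambda)\tau+2(\lambda,\fz))}\varphi(\tau,\fz),&&\lambda,\mu\in E_8,\\
\varphi\Big(\gamma\tau,\frac{\fz}{c\tau+d}\Big)&=(c\tau+d)^ke^{\pi im\frac{c(\fz,\fz)}{c\tau+d}}\varphi(\tau,\fz),&&\gamma=\begin{pmatrix}*&*\\c&d\end{pmatrix}\in\mathrm{SL}_2(\ZZ),
\end{align*}
and whose Fourier expansion has no negative powers of $q$. We do not assume invariance under the Weyl group $W(E_8)$ unless we say so. The expansion lies in
$$
\cO=\CC[E_8][[q]],
$$
where $\CC[E_8]$ is the group ring spanned by the functions $e^{2\pi i(\ell,\fz)}$. The polynomial ring $\cQ=\cJ[E_2]$ is bigraded by weight and index, and it embeds in $\cO[q^{-1}]$. A homogeneous element of $\cJ$ is a weak Jacobi form if and only if it lies in $\cO$. By the theta decomposition, a holomorphic function with the first transformation law for $m=1$ is the product of $A_1$ and a function of $\tau$.

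A \emph{semi-invariant} of polynomials $a,b$ as in \eqref{eq:curve} is a polynomial in their coefficients which is unchanged by translations of $u$.

\begin{definition}
A pair $(a,b)$ is \emph{admissible} if it has the following properties.
\begin{itemize}
\item[(i)] $a_0=E_4$ and $b_0=E_6$.
\item[(ii)] $a_i$ and $b_j$ are $W(E_8)$-invariant meromorphic Jacobi forms of weights $4-6i$ and $6-6j$ and of indices $i$ and $j$.
\item[(iii)] Every homogeneous semi-invariant of $(a,b)$ is a weak Jacobi form.
\end{itemize}
\end{definition}

\begin{theorem}[Sakai \cite{Sak22}]\label{th:Sakai}
The pair of Eguchi and Sakai is admissible. Substituting its coefficients gives an isomorphism from the ring of semi-invariants of a general quartic and a general sextic onto the ring of $W(E_8)$-invariant weak Jacobi forms.
\end{theorem}

In particular the semi-invariant $3E_6a_1-2E_4b_1$, of weight $4$ and index $1$, is a non-zero multiple of $A_1$. A scaling of $u$ makes it equal to $-1728A_1$, and then a translation gives \eqref{eq:norm}.

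Theorem \ref{th:Sakai} contains the following bound, which was conjectured by Sun and Wang \cite{SW21}.

\begin{lemma}\label{lem:weight}
A non-zero weak Jacobi form of weight $k$ and index $m$ satisfies $k\geq-4m$. If it is $W(E_8)$-invariant, then $k\geq-4$ for $m=2$ and $k\geq-8$ for $m=3$.
\end{lemma}
\begin{proof}
Consider a semi-invariant of index $m$ and of degrees $r$ and $s$ in the coefficients of $a$ and $b$. It has weight $k=4r+6s-6m$. It is the leading coefficient of a covariant of order $4r+6s-2m=k+4m$, so this number is non-negative. This proves the bound for invariant forms. For a general form we apply it to the product of all conjugates under $W(E_8)$. The last sentence is due to Wang \cite[\S5]{Wan21}.
\end{proof}

We turn to the invariants $N_{g,\beta}$. Let $S_1\to\PP^1$ be a second rational elliptic surface with irreducible fibres, section $\sigma_1$ and fibre class $\ff_1$. We assume that the singular fibres of $S_1$ and $S$ lie over disjoint sets. Then
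$$
M=S_1\times_{\PP^1}S
$$
is a smooth projective Calabi--Yau threefold, the Schoen threefold. Let $p_1$ and $p$ be its two projections. The divisor $p_1^{-1}(\sigma_1)$ is a copy of $S$ with normal bundle $K_S=-\ff$. A stable map whose class projects to $n\sigma_1$ with $n>0$ lands in this divisor, and the pull-back of $K_S$ to its domain has no non-zero section. Hence $N_{g,\beta}$ is the Gromov--Witten invariant of $M$ in the class with projections $(n\sigma_1,\beta)$, where $n=\beta\cdot\ff$.

\begin{theorem}[Oberdieck--Pixton \cite{OP19}]\label{th:OP}
The function $\eta^{12n}Z_{g,n}$ is a polynomial in $E_2$ whose coefficients are weak Jacobi forms of index $n$. It has weight $2g-2+6n$, and
\begin{equation}\label{eq:OP}
24\frac{\partial Z_{g,n}}{\partial E_2}=n(n+1)Z_{g-1,n}+\sum_{\substack{g_1+g_2=g\\ n_1+n_2=n}}n_1n_2Z_{g_1,n_1}Z_{g_2,n_2}.
\end{equation}
\end{theorem}

We explain how this form of the statement is obtained. In \cite{OP19} the potentials $\mathsf F_{g,\mathsf k}$ of $p_1\colon M\to S_1$, for $\mathsf k\in H_2(S_1,\ZZ)$, are shown to be $E_8$ quasi-Jacobi forms divided by $\eta^{12\,\mathsf k\cdot\ff_1}$. With $C_2=-E_2/24$ they satisfy
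$$
\frac{d}{dC_2}\mathsf F_{g,\mathsf k}=(\mathsf k+K_{S_1})\cdot\mathsf k\;\mathsf F_{g-1,\mathsf k}+\sum(\mathsf k_1\cdot\mathsf k_2)\,\mathsf F_{g_1,\mathsf k_1}\mathsf F_{g_2,\mathsf k_2}.
$$
We take $\mathsf k=n\sigma_1$. Translations by sections are automorphisms of $S$, so $Z_{g,n}$ obeys the elliptic transformation law of index $n$ exactly. A quasi-Jacobi form with this property is a polynomial in $E_2$ over the Jacobi forms; see \cite[\S1]{OP19}.

From now on we use the variables
$$
v=\eta^{12}Q,\qquad y=q^{1/2}Q,\qquad\text{and the operator}\quad \partial=Q\frac{\partial}{\partial Q}.
$$
Since $v/y$ is a unit of $\cO$, we have $\cO[[v]]=\cO[[y]]$. The class $\beta$ contributes the monomial $y^{\beta\cdot\ff}q^{\beta\cdot\sigma}e^{2\pi i(\ell(\beta),\fz)}$ to $F_g$. The next lemma is a geometric form of the vanishing condition used in \cite{MNVW98}.

\begin{lemma}\label{lem:flop}
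Put $c_0=1$ and $c_g=|B_{2g}|/(2g\,(2g-2)!)$ for $g\geq1$. Then
$$
F_g=c_g\Li_{3-2g}(y/q)+G_g,\qquad G_g\in y\,\cO[[y]].
$$
\end{lemma}
\begin{proof}
The curve $\sigma$ has normal bundle $\mathcal O_{\PP^1}(-1)^{\oplus2}$ in the threefold, so $N_{g,n\sigma}=c_gn^{2g-3}$ by \cite{FP00}. It remains to show that $\beta\cdot\sigma\geq0$ whenever $N_{g,\beta}\neq0$ and $\beta\notin\ZZ\sigma$.

Contracting $\sigma_1$ and $\sigma$ gives del Pezzo surfaces $S_1'$ and $S'$ of degree one. The morphism $M\to S_1'\times S'$ contracts only the curve $C=\sigma_1\times_{\PP^1}\sigma$. The divisor $T=p^{-1}(\sigma)\cong S_1$ satisfies $T\cdot C=-1$, so the flop $M^+$ of $C$ is projective. The strict transform $T^+$ is isomorphic to $S_1'$. The pull-back $H$ of $-K_{S_1'}$ to $M^+$ is nef, and it is ample on $T^+$.

By Li and Ruan \cite{LR01}, the invariants of classes which are not multiples of $C$ are unchanged by the flop. Therefore $\beta$ corresponds to an effective class $\beta^+$ on $M^+$ with
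$$
H\cdot\beta^+=0,\qquad T^+\cdot\beta^+=\sigma\cdot\beta .
$$
Every component of a curve in the class $\beta^+$ has degree zero on $H$, so it is not contained in $T^+$. Thus $\sigma\cdot\beta\geq0$.
\end{proof}

\section{The proof of Theorem \ref{th:low}}\label{sec:low}
In this section $\omega$, $u$, $a$ and $b$ are defined from $F_0$ and $F_1$. At the end we identify them with the objects of the introduction.

A series in $\cQ((v))$ has \emph{type} $(k,m)$ if its coefficient of $v^n$ has weight $k-6n$ and index $m+n$ for all $n$. Types add under multiplication. By Theorem \ref{th:OP}, the series $F_g=\sum F_{g,n}v^n$ has type $(2g-2,0)$. A series is \emph{regular} if it lies in $\cO((v))$. Equation \eqref{eq:OP} shows that $\Delta F_{0,1}$ is a weak Jacobi form of weight $4$ and index $1$, and Lemma \ref{lem:flop} fixes its constant term. Thus
$$
F_{0,1}=A_1/\Delta.
$$

\begin{lemma}\label{lem:Weyl}
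The series $F_0$ and $F_1$ are $W(E_8)$-invariant.
\end{lemma}
\begin{proof}
Let $\rho\in W(E_8)$. Suppose that $(g,n)$ is lexicographically minimal with $\rho F_{g,n}\neq F_{g,n}$, and that $g\leq1$. The difference is independent of $E_2$ by \eqref{eq:OP}, and it lies in $\cO$ by Lemma \ref{lem:flop}. It is thus a weak Jacobi form of index $n$ and weight $2g-2-6n<-4n$. This contradicts Lemma \ref{lem:weight}.
\end{proof}

Put $w=-\partial^2F_0$ and $\theta=q\,d/dq$. For a quasimodular form $E$ of weight $k$ let
$$
\wt E=\sum_{j\geq0}\frac{w^j}{j!}\,\theta^jE .
$$
This is the expansion of $E(\tau+w/2\pi i)$, and it has type $(k,0)$. We define a series of type $(6,-1)$ by
\begin{equation}\label{eq:omega}
\omega=v\,e^{2F_1}\big(\wt\Delta/\Delta\big)^{1/6}.
\end{equation}
We also introduce the following derivation of $\cQ((v))$:
$$
\fd=\frac{\partial}{\partial E_2}-\frac{\partial F_0}{12}\,\partial .
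$$
Here $\partial F_0=Q\,\partial F_0/\partial Q$ acts by multiplication. The next computation is a formal version of the relation between the modular anomaly and the periods found in \cite{MNW98,Sak17}.

\begin{lemma}\label{lem:d}
We have $\fd\partial=\partial\fd-\frac{w}{12}\partial$ and
$$
\fd\wt E_2=1+\frac w6\wt E_2,\qquad \fd\omega=\frac{w}{12}\,\omega,\qquad \fd\wt E=\frac{kw}{12}\wt E\quad\text{for $E$ modular of weight $k$}.
$$
\end{lemma}
\begin{proof}
The commutation rule is immediate. In genus zero \eqref{eq:OP} says that the derivative of $F_0$ with respect to $E_2$ is $(\partial F_0)^2/24$. This gives $\fd(\partial F_0)=0$, and then $\fd w=-w^2/12$. For a quasimodular form $E$ of weight $k$, Ramanujan's identities give
$$
\frac{\partial}{\partial E_2}\theta^jE=\theta^j\frac{\partial E}{\partial E_2}+\frac{j(k+j-1)}{12}\,\theta^{j-1}E .
$$
Hence
$$
\fd\wt E=\wt{\frac{\partial E}{\partial E_2}}+\frac w{12}\sum_j(k+j)\frac{w^j}{j!}\theta^jE-\frac w{12}\sum_jj\,\frac{w^j}{j!}\theta^jE=\wt{\frac{\partial E}{\partial E_2}}+\frac{kw}{12}\wt E .
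$$
In genus one \eqref{eq:OP} reads $24\,\fd F_1=\partial^2F_0+\partial F_0$. Since $\fd v/v=-\partial F_0/12$, we obtain
$$
\frac{\fd\omega}{\omega}=-\frac{\partial F_0}{12}+\frac{-w+\partial F_0}{12}+\frac w6=\frac w{12}.\qedhere
$$
\end{proof}

Neither $F_0$ nor $F_1$ is regular. Their singular parts cancel in $\omega$.

\begin{lemma}\label{lem:reg}
The series $\wt q=qe^w$ and $\wt\Delta$ are each equal to $q-y$ times a unit of $\cO[[y]]$. The series $\wt E_2$, $\wt E_4$, $\wt E_6$ lie in $\cO[[y]]$, and $\omega\in v+v^3\cO[[v]]$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:flop} we have $w=\log(1-y/q)-\partial^2G_0$, so
$$
\wt q=(q-y)\,e^{-\partial^2G_0}.
$$
This element lies in the ideal $(q,y)$ of $\cO[[y]]$, and $\wt E$ is obtained by substituting it into the $q$-expansion of $E$. This proves the claims on $\wt\Delta$ and $\wt E_k$. Next,
$$
e^{2F_1}=(1-y/q)^{-1/6}e^{2G_1},\qquad e^{w/6}=(1-y/q)^{1/6}e^{-\partial^2G_0/6}.
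$$
Therefore
$$
\omega=v\,e^{2G_1-\partial^2G_0/6}\prod_{j\geq1}\Big(\frac{1-\wt q^{\,j}}{1-q^j}\Big)^4\in v+v^2\cO[[v]].
$$
Write $\omega=v+\omega_2v^2+\cdots$. The coefficient of $v$ in the equation $\fd\omega/\omega=w/12$ gives $\partial\omega_2/\partial E_2=0$. Thus $\omega_2$ is a weak Jacobi form of weight $-6$ and index $1$, and it vanishes.
\end{proof}

By Lemma \ref{lem:reg} the series $1/\omega$ has no constant term. So there is a unique series $u_0=v^{-1}+O(v)$ with $\partial u_0=-1/\omega$. It is regular and of type $(-6,1)$. Lemma \ref{lem:d} gives $\partial\fd u_0=0$, so $\fd u_0$ equals its constant term, which is $F_{0,1}/12$. We define
\begin{equation}\label{eq:u}
u=u_0-\frac{E_2A_1}{12\Delta}.
\end{equation}
Then $\fd u=0$ and $\partial u=-1/\omega$. The coordinate $u$ is adapted to modularity and $u_0$ to regularity. The following lemma uses both.

\begin{lemma}\label{lem:tail}
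Let $R\in\cQ((v))$ be a regular series of type $(k,m)$ with $\fd R=0$. If $k+4m<2$, then $R\in\cJ[u]$.
\end{lemma}
\begin{proof}
Expand
$$
R=\sum_jr_ju^{-j}=\sum_js_ju_0^{-j}.
$$
Since $\fd R=\fd u=0$, each $r_j$ lies in $\cJ$. It has weight $k-6j$ and index $m+j$. Since $R$ and $u_0$ are regular and $u_0$ has leading coefficient $1$, each $s_j$ lies in $\cO$.

Suppose that $r_j\neq0$ for some $j\geq1$, and take the least such $j$. The difference $u-u_0$ does not involve $v$. Hence polynomials in $u$ are polynomials in $u_0$, and $r_j=s_j$. Thus $r_j$ is a weak Jacobi form. Its weight plus four times its index equals $k+4m-2j<0$, which contradicts Lemma \ref{lem:weight}.
\end{proof}

We now put
\begin{equation}\label{eq:ab}
a=\wt E_4/\omega^4,\qquad b=\wt E_6/\omega^6 .
\end{equation}

\begin{proposition}\label{prop:poly}
The series $a$ and $b$ are polynomials in $\cJ[u]$ of degrees $4$ and $6$. They form an admissible pair and satisfy \eqref{eq:norm}.
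\end{proposition}
\begin{proof}
They are regular by Lemma \ref{lem:reg} and are killed by $\fd$ by Lemma \ref{lem:d}. Their types are $(-20,4)$ and $(-30,6)$, so Lemma \ref{lem:tail} applies. The leading terms are $E_4u^4$ and $E_6u^6$. The weights and indices of the coefficients follow from the types, and Weyl invariance follows from Lemma \ref{lem:Weyl}. A semi-invariant can be computed in the coordinate $u$, where it lies in $\cJ$, or in the coordinate $u_0$, where it lies in $\cO$. Hence the pair is admissible.

Finally, $w=-F_{0,1}v+O(v^2)$ and $v^{-1}=u+E_2F_{0,1}/12+O(u^{-1})$. This gives
$$
a_1=\Big(\frac{E_2E_4}{3}-\theta E_4\Big)F_{0,1}=\frac{E_6A_1}{3\Delta},\qquad
b_1=\Big(\frac{E_2E_6}{2}-\theta E_6\Big)F_{0,1}=\frac{E_4^2A_1}{2\Delta}.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:unique}
There is only one admissible pair satisfying \eqref{eq:norm}.
\end{lemma}
\begin{proof}
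Let $(a,b)$ and $(\hat a,\hat b)$ be two different such pairs. Let $k\geq2$ be minimal such that one of the differences $a_k-\hat a_k$, $b_k-\hat b_k$ is non-zero, where $a_k=\hat a_k=0$ for $k>4$. By minimality, these two differences do not change if we translate $u$ by the same amount in both pairs.

First translate so that $a_1=\hat a_1=0$. The new coefficients are semi-invariants divided by powers of $E_4$. So the differences are holomorphic where $E_4\neq0$, and they have no negative powers of $q$. Translating instead so that $b_1=\hat b_1=0$ shows that they are holomorphic where $E_6\neq0$. They are therefore $W(E_8)$-invariant weak Jacobi forms of index $k$ and of weights $4-6k$ and $6-6k$.

For $k\geq4$ both weights are less than $-4k$. For $k=2$ they are at most $-6$, and for $k=3$ they are at most $-12$. In each case Lemma \ref{lem:weight} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:low}]
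By Theorem \ref{th:Sakai}, Proposition \ref{prop:poly} and Lemma \ref{lem:unique}, the polynomials \eqref{eq:ab} are those of Eguchi and Sakai. Equations \eqref{eq:periods} have a unique formal solution with the prescribed leading terms, because
$$
6E_6\,\theta E_4-4E_4\,\theta E_6=3456\,\Delta\neq0 .
$$
Comparing with \eqref{eq:ab}, we see that the series \eqref{eq:omega} is the period $\omega$ and that $\wt\tau=\tau+w/2\pi i$. The relations $\partial u=-1/\omega$ and $u=v^{-1}+O(1)$ are the mirror map \eqref{eq:mirror}. The two formulas of the theorem are now the definition of $w$ and equation \eqref{eq:omega}.
\end{proof}

\section{The proof of Theorem \ref{th:high}}\label{sec:high}
On $\cQ((v))$ the derivative with respect to $u$ is $-\omega\partial$. It preserves regularity. Hence the ring
$$
\cB=\cJ[u]\cap\cO((v)),
$$
which contains $a$, $b$ and $D$, is closed under $d/du$. Note that $D=\wt\Delta/\omega^{12}$ has type $(-60,12)$, and that it equals $q-y$ times a unit of $\cO((v))$. We write
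$$
\varepsilon=\wt E_2/\omega^2,\qquad \widehat F_1=F_1+\tfrac12\log v .
$$
The series $\varepsilon$ is regular of type $(-10,2)$. We give the indeterminate $e$ the same type.

\begin{lemma}\label{lem:calc}
We have $\omega'/\omega=(\varepsilon U-V)/12$ and $\widehat F_1'=(\delta P_1)(u,\varepsilon)$. For every $P\in\cJ[u,D^{-1},e]$,
$$
\frac{d}{du}P(u,\varepsilon)=(\delta P)(u,\varepsilon),\qquad \fd\,P(u,\varepsilon)=\omega^{-2}\frac{\partial P}{\partial e}(u,\varepsilon).
$$
\end{lemma}
\begin{proof}
Take the logarithmic derivative of $a^3/b^2=\wt E_4^3/\wt E_6^2$. Ramanujan's identities give
$$
\frac{3a'}{a}-\frac{2b'}{b}=\frac{1728\wt\Delta}{\wt E_4\wt E_6}\,w',\qquad\text{that is,}\qquad w'=\frac{U}{\omega^2}.
$$
The logarithmic derivative of $\wt\Delta=D\omega^{12}$ is then $\varepsilon U=V+12\omega'/\omega$. This is the first formula. By \eqref{eq:omega},
$$
\widehat F_1'=\frac{\omega'}{2\omega}-\frac{\varepsilon U}{12}=-\frac{\varepsilon U+V}{24}.
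$$
From $\theta E_2=(E_2^2-E_4)/12$ we get
$$
\varepsilon'=\frac{(\varepsilon^2-a)U}{12}-2\varepsilon\frac{\omega'}{\omega},
$$
which agrees with \eqref{eq:delta}. Finally, Lemma \ref{lem:d} gives $\fd\varepsilon=\omega^{-2}$, and $\fd$ kills $\cJ[u,D^{-1}]$.
\end{proof}

\begin{proposition}\label{prop:fg}
For $g\geq2$ there are elements $P_g\in D^{2-2g}\cB[e]$, of type $(2g-2,0)$ and of degree at most $3g-3$ in $e$, which satisfy \eqref{eq:HAE} and $\widehat F_g=P_g(u,\varepsilon)$.
\end{proposition}
\begin{proof}
For $g\geq2$ equation \eqref{eq:OP} can be written as
\begin{equation}\label{eq:dFg}
24\,\fd\widehat F_g=\partial^2\widehat F_{g-1}+\sum_{h=1}^{g-1}\partial\widehat F_h\,\partial\widehat F_{g-h}.
\end{equation}
The terms involving $F_0$ have been absorbed into $\fd$, and the term $\partial F_{g-1}$ into $\widehat F_1$. For $g=2$ the constant $1/4$ in $(\partial\widehat F_1)^2$ is matched by the summand $E_2/96$ of $\widehat F_2$.

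We argue by induction on $g$. Let $24R_g$ be the right side of \eqref{eq:HAE}. We have
$$
\partial=-\omega^{-1}\frac d{du},\qquad \partial^2=\omega^{-2}\Big(\frac{d^2}{du^2}-\frac{\omega'}{\omega}\frac d{du}\Big).
$$
So \eqref{eq:dFg} and Lemma \ref{lem:calc} give $\fd\widehat F_g=\omega^{-2}R_g(u,\varepsilon)$.

The elements $\delta P_1$ and $eU-V$ lie in $D^{-1}\cB[e]$ and have degree one in $e$. The derivation $\delta$ maps $D^{-j}\cB[e]$ to $D^{-j-1}\cB[e]$ and raises the degree in $e$ by at most one. Hence $R_g\in D^{2-2g}\cB[e]$ has degree at most $3g-4$. Let $P^\circ$ be its primitive in $e$ without constant term. Then
$$
r=\widehat F_g-P^\circ(u,\varepsilon)
$$
has type $(2g-2,0)$ and is killed by $\fd$.

The product $(q-y)^{2g-2}\Li_{3-2g}(y/q)$ is a polynomial in $q$ and $y$. By Lemma \ref{lem:flop}, the series $D^{2g-2}\widehat F_g$ is regular, and therefore so is $D^{2g-2}r$. The type $(k,m)$ of $D^{2g-2}r$ satisfies $k+4m=-11(2g-2)$. Lemma \ref{lem:tail} shows that $D^{2g-2}r\in\cB$. We take $P_g=P^\circ+r$.
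\end{proof}

Let $K$ be the fraction field of $\cJ$. It is a subfield of
$$
L=\operatorname{Frac}(\CC[E_8])((q)),
$$
which carries the $q$-adic valuation.

\begin{lemma}\label{lem:irr}
The polynomial $D$ is irreducible of degree $12$ in $K[u]$.
\end{lemma}
\begin{proof}
As a polynomial in $u_0$, it has coefficients in $\cO$ and leading term $\Delta u_0^{12}$. Modulo $q$ we have $\wt\Delta=-y+O(y^2)$ and $\omega=y+O(y^2)$, so the coefficient of $u_0^{11}$ is congruent to $-1$. By the Newton polygon, exactly one root in the coordinate $u_0$ has negative valuation, and this root is simple.

Suppose that $D$ is reducible. Then it has a monic factor $D_1\in K[u]$ of positive degree which does not vanish at that root. Let $c\in K$ be the mean of the roots of $D_1$ in the coordinate $u$. By \eqref{eq:u},
\begin{equation}\label{eq:val}
c+\frac{E_2A_1}{12\Delta}\quad\text{has non-negative valuation.}
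\end{equation}

The polynomial $D/\Delta$ is monic over $\cJ$, so $c$ is integral over $\cJ$. Thus $c$ is a holomorphic function on $\HH\times(E_8\otimes\CC)$. The bigrading, with $u$ in degree $(-6,1)$, defines an action of $(\CC^*)^2$ on $K[u]$ for which $D$ is an eigenvector. This divisible group permutes the finitely many factors of $D$ up to scalars, so it fixes each of them. Hence $c$ is an eigenvector of degree $(-6,1)$. Its ideal of denominators in $\cJ$ is then homogeneous, and $c$ is a quotient of homogeneous elements. It follows that $c$ transforms as a Jacobi form of weight $-6$ and index $1$.

We conclude that $c=\varphi A_1$, where $\varphi$ is a modular form of weight $-10$ which is holomorphic on $\HH$ and meromorphic at the cusp. Since $A_1=1+O(q)$, condition \eqref{eq:val} gives $\Delta\varphi=-\frac1{12}+O(q)$. This is a non-zero holomorphic modular form of weight $2$ on $\mathrm{SL}_2(\ZZ)$, which does not exist.
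\end{proof}

At a simple zero $u_*$ of $D$, neither $a$ nor $b$ vanishes. The series in Theorem \ref{th:high}(3) are then determined by
\begin{equation}\label{eq:local}
\frac{\Delta(q_*)}{E_4(q_*)^3}=\frac{D}{a^3},\qquad \omega_*^2=\frac{a\,E_6(q_*)}{b\,E_4(q_*)}.
\end{equation}
In particular the gap condition makes sense formally for a root of $D$ in any field extension of $K$.

\begin{lemma}\label{lem:one}
There is a root $u_*\in L$ of $D$ at which the gap condition holds for every $g\geq2$.
\end{lemma}
\begin{proof}
The substitution $y=qe^t$ converges $q$-adically in each power of $t$. It defines an $\cO[q^{-1}]$-algebra homomorphism
$$
\iota\colon\cO((v))[q^{-1}]\longrightarrow\cO[q^{-1}][[t]],\qquad \iota\circ\partial=\frac d{dt}\circ\iota .
$$
Its domain contains $\cJ$, $u$, $\omega^{\pm1}$, $\wt q$ and the $\wt E_k$. Let $u_*$ be the value of $\iota u$ at $t=0$. By Lemma \ref{lem:reg}, both $\iota\wt q$ and $\iota D$ are equal to $1-e^t$ times a unit. Thus $D(u_*)=0$. The derivative $d(\iota u)/dt=-1/\iota\omega$ is a unit, so $t$ is a local parameter at $u_*$, and
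$$
t=-\int_{u_*}^u\iota\omega\,du .
$$
Since $\iota\wt E_k=E_k(\iota\wt q)$, applying $\iota$ to \eqref{eq:ab} identifies the local series:
$$
q_*=\iota\wt q,\qquad \omega_*^2=\iota\omega^2,\qquad E_2(q_*)/\omega_*^2=\iota\varepsilon,\qquad t_*^2=t^2 .
$$

Now multiply the identity $\widehat F_g=P_g(u,\varepsilon)$ by $D^{2g-2}$, apply $\iota$, and divide by $\iota D^{2g-2}$. By Lemma \ref{lem:flop} we obtain
$$
P_g\big(u,E_2(q_*)/\omega_*^2\big)=c_g\Li_{3-2g}(e^t)+O(1).
$$
It remains to note that
$$
\Li_{3-2g}(e^t)=(2g-3)!\,t^{2-2g}+O(1),\qquad c_g\,(2g-3)!=\frac{|B_{2g}|}{2g(2g-2)}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:high}]
Parts (1) and (2) are Proposition \ref{prop:fg}.

For (3), expand the difference of the two sides in powers of $u-u_*$. By \eqref{eq:local}, each polar coefficient has the form
$$
\frac{N(u_*)}{(abD')(u_*)^j},
$$
where $N\in\cJ[u]$ and $j\geq0$ do not depend on the root. By Lemma \ref{lem:one}, $N$ vanishes at one root of $D$. By Lemma \ref{lem:irr}, it is divisible by the monic polynomial $D/\Delta$ in $K[u]$, and hence in $\cJ[u]$. So $N$ vanishes at every zero of $D$, for every value of $(\tau,\fz)$. This proves (3).

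For the last assertion, suppose that $P_h$ is known for $h<g$. Two solutions of \eqref{eq:HAE} differ by an element of $\cJ[u,D^{-1}]$. All roots of $D$ over $K$ are simple by Lemma \ref{lem:irr}. If both solutions satisfy (3), their difference has no finite poles. If both give $F_g=O(u^{-1})$, it also vanishes at infinity, so it is zero.
\end{proof}

\section{Some questions}\label{sec:q}
We have treated only the unrefined free energies. The refined ones of \cite{HKP13} are expected to satisfy an analogue of \eqref{eq:OP}. Does the argument of \S\ref{sec:high} extend to them, once the analogues of Theorem \ref{th:OP} and Lemma \ref{lem:flop} are supplied?

By Theorem \ref{th:high}, the coefficients of $P_g$ have no finite poles outside the zeros of $D$, for any value of the masses. Part (3) describes $P_g$ only at the simple zeros. For special $\fz$ the curve \eqref{eq:curve} acquires additive fibres, and we do not know a closed formula for the polar part of $P_g$ there.

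\end{document}
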